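\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bM}{\mathbf M}
\newcommand{\uu}{\underline u}
\newcommand{\uw}{\underline w}
\newcommand{\uF}{\underline F}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
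\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Justification of Whitham's modulation theory]{Exponentially accurate solutions of singular evolution equations. Application to Whitham's modulation theory for the water-waves and Green-Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Whitham's modulation equations describe slowly modulated trains of gravity waves of finite amplitude. The result holds for the full water-waves equations, in one or two horizontal dimensions and over a bottom with variations of order one, and also for the Green-Naghdi equations. If $\eps$ is the ratio of the wavelength to the scale of the modulation, analytic modulations give rise to exact solutions that exist for times of order $1/\eps$ and differ from Whitham's ansatz by $O(\eps)$. The underlying periodic waves may have any amplitude, subject to a nondegeneracy condition, and need not be stable. If their steepness is small, but independent of $\eps$, the approximation is valid up to any time preceding shocks and caustics. The proof combines two general theorems. The first constructs approximate solutions with exponentially small residual, and the second is a Nash-Moser theorem that tolerates exponentially large constants.
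\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}

Consider a layer of water with depth of order one, over a bottom $z=b(X)$ that varies on the long scale $X=\eps x$, and let $T=\eps t$. The number $\mu=\eps^2$ is the shallowness parameter. Alvarez-Samaniego and Lannes \cite{AL1} used a Nash-Moser scheme to solve the Green-Naghdi equations on a $T$-interval independent of $\mu$, and obtained the corresponding result for the water-waves equations in \cite{AL2}. See \cite{FM} for longer times when the waves are small. In these works the data are smooth functions of $X$, and the limit $\eps\to0$ is governed by the Saint-Venant equations.

This leaves out the motions in which dispersion and nonlinearity both act at leading order, such as a swell approaching a coast or the interior of an undular bore. The surface is then of the form
\begin{equation}\label{ansatz}
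\zeta\simeq b(X)+H\big(S(T,X)/\eps,T,X\big),
\end{equation}
where $\theta\mapsto H(\theta,T,X)$ is the profile of a periodic traveling wave of finite amplitude. For such data the local theory covers a bounded number of wave periods, that is $T=O(\eps)$, which is too short for the modulation to evolve. Whitham \cite{W1,W2} predicted that, for $T=O(1)$, the mean depth $\bar h$, the mean current $V$, the wave action $\cA$ and the wavenumber $k=\nabla S$ obey
\begin{equation}\label{Wh}
\begin{aligned}
\partial_T\bar h+\nabla\cdot Q&=0,&\qquad \partial_TV+\nabla\gamma&=0,\\
\partial_T\cA+\nabla\cdot\cB&=0,&\qquad \partial_Tk+\nabla\omega&=0,
\end{aligned}
\end{equation}
where the mass flux $Q$, the Bernoulli constant $\gamma$, the action flux $\cB$ and the frequency $\omega$ are those of the periodic wave with these parameters. For the Green-Naghdi equations the analogous system is studied in \cite{EGS,TGS}.

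Formal expansions behind (\ref{Wh}) go back to \cite{Luke,W3}, and the relation between modulation systems and the spectrum of periodic waves is well understood (e.g. \cite{BNR,BMR}). Nonlinear validity is known for integrable equations \cite{LL,DVZ}, and for equations of Schr\"odinger type, whose periodic waves are plane waves \cite{Gerard,Grenier,DS,BKS,BKZ}. For water waves, modulations have been justified in the weakly nonlinear regime where the steepness is $O(\eps)$ (e.g. \cite{TW,DSW}). To our knowledge, (\ref{Wh}) has not been justified for waves of fixed steepness, either for the water-waves or for the Green-Naghdi equations. One obstacle is that Stokes waves are unstable \cite{BM,BMV,HY}, so that perturbations may grow like $e^{CT/\eps}$. Another is that the water-waves equations are quasilinear and nonlocal, and their linearization loses derivatives.

We justify (\ref{Wh}) for both models, in horizontal dimension $d=1,2$ and with topography. Theorem \ref{thA} covers nondegenerate waves of arbitrary amplitude on a $T$-interval independent of $\eps$. Theorem \ref{thB} shows that, for small but fixed steepness, this interval can be any one on which the underlying current and the rays of linear geometric optics remain regular. The modulations are assumed analytic and periodic in $X$, and the data are prepared. We do not treat the edges of a bore, where the amplitude or the wavenumber vanishes.

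We construct an approximate solution with residual $e^{-c/\eps}$, which outweighs the growth $e^{CT/\eps}$. This strategy is due to G\'erard \cite{Gerard} for the semiclassical Schr\"odinger equation. Here the profile is itself the solution of a free boundary problem. We write the exact two-scale equations as a system of conservation laws coupled to a constraint, and solve it by one contraction in an algebra of divergent series. The norms are modeled on those of Nagumo \cite{Nagumo} and of Boutet de Monvel and Kr\'ee \cite{BK}. To pass to an exact solution we follow the stability argument of \cite[Section 3.3]{AL1}, with constants that are now exponentially large.

\subsection{Organization of the paper}

The assumptions of the two general theorems are listed in Section \ref{secass}, and the theorems are stated and proved in Section \ref{secgen}. Section \ref{secWW} deals with the water-waves equations: the main results are in Section \ref{secmain} and their proof occupies Sections \ref{secapp}--\ref{secend}. The Green-Naghdi equations are treated in Section \ref{secGN}.

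\subsection{Notations}
- We take $d\in\{1,2\}$, $\T=\R/2\pi\mathbb Z$ and $\T^d_\eps=(\R/2\pi\eps^{-1}\mathbb Z)^d$. The slow variables are $Z=(T,X)=(\eps t,\eps x)$, with $X\in\T^d$ and $x\in\T^d_\eps$.\\
- The mean over $\theta\in\T$ is $\av{\cdot}$, and the $L^2$ scalar product is $(\cdot,\cdot)$.\\
- A function is analytic on a compact set if it is real-analytic near this set. Banach spaces are complexified when needed, and $|u|^2$ then means $u\cdot u$.\\
- The constants $C$, and those implicit in $\lesssim$ and $\approx$, are independent of $\eps$ and of the parameter $a$ below.

\subsection{Main assumptions}\label{secass}

The first two assumptions concern systems of the form
\begin{equation}\label{sys}
\cE(a,J_\eps W)=0,\qquad
\partial_TP+\sum_{j=1}^d\partial_{X_j}\cF_j(a,J_\eps W)+\cC P=0.
\end{equation}
The unknown $W=(P,Y)$ is a function of $Z$ with values in $\C^{d'}\times\fY$, where $\fY$ is a Banach space, and $J_\eps W=((\eps\partial_Z)^\beta W)_{|\beta|\le2}$. The map $\cE$ takes its values in a Banach space, $a$ is a parameter, and $\cC$ is a first order differential operator in $X$ with analytic coefficients depending on $Z$. In the applications $P$ collects the parameters of a wave and $Y$ its profile; $a$ and $\cC$ are only used for Theorem \ref{thB}.

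\begin{assumption}\label{as1}
There is an analytic solution $W^0=(P^0,Y^0)$ of (\ref{sys}) for $a=\eps=0$ on $[0,T_*]\times\T^d$. Near the points $(0,J_0W^0(Z))$, the maps $\cE$ and $\cF_j$ are holomorphic and real for real arguments. At these points the derivative $\cE_Y$ is an isomorphism.
\end{assumption}

Eliminating $Y$, the linearization of the limit system at $W^0$ is
$$
L\dot P:=\partial_T\dot P+\sum_j\partial_{X_j}\big((\cF_{j,P}-\cF_{j,Y}\cE_Y^{-1}\cE_P)\dot P\big)+\cC\dot P .
$$
The next assumption is only needed to reach the time $T_*$.

\begin{assumption}\label{as2}
The operator $L$ is block triangular, and each diagonal block is symmetric hyperbolic with an analytic symmetrizer depending on $Z$ only.
\end{assumption}

The third assumption concerns the evolution equation itself. For $I=[0,t_1]$, let
$$
\mathbb E^s=C^2(I;H^s(\T^d_\eps))^2,\qquad
\mathbb F^s=C^1(I;H^s(\T^d_\eps))^2\times H^s(\T^d_\eps)^2,
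$$
and denote both norms by $\|\cdot\|_s$.

\begin{assumption}\label{as3}
There are $m\ge1$ and $\Lambda\ge3$ such that $\Phi$ is a $C^2$ map from the ball $\{\|U\|_{2m}\le1/\Lambda\}$ of $\mathbb E^{2m}$ to $\mathbb F^m$, and for all $U\in\mathbb E^{25m}$ in this ball:
\begin{enumerate}
\item $\|\Phi(U)\|_{24m}\le\Lambda(1+\|U\|_{25m})$;
\item $\|\Phi'(U)\dot U\|_m\le\Lambda\|\dot U\|_{2m}$ and $\|\Phi''(U)(\dot U,\dot U)\|_m\le\Lambda\|\dot U\|_{2m}^2$;
\item for all $g\in\mathbb F^{24m}$, the equation $\Phi'(U)\dot U=g$ has a solution with
$$
\|\dot U\|_0\le\Lambda\|g\|_m,\qquad
\|\dot U\|_{23m}\le\Lambda\big(\|g\|_{24m}+\|U\|_{24m}\|g\|_m\big).
$$
\end{enumerate}
\end{assumption}

\section{Two general theorems}\label{secgen}

\subsection{Statement of the theorems}

\begin{theorem}\label{th1}
Under Assumption \ref{as1}, there exist $T_1\in(0,T_*]$, positive constants $a_0,c,C$ and a complex neighborhood $\cO'$ of $[0,T_1]\times\T^d$ such that the following holds for $|a|<a_0$ and $Z\in\cO'$.\\
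{\bf i.} The system (\ref{sys}) has a unique formal solution $\sum_n\eps^nW_n(a,Z)$ with holomorphic coefficients such that $W_0(0,\cdot)=W^0$ and $P=P^0$ at $T=0$. It is real for real arguments, and $\|W_n\|\le C^{n+1}n!$.\\
{\bf ii.} For small $\eps$, there is $N=N(\eps)$ such that $W^\eps=\sum_{n\le N}\eps^nW_n$ satisfies
$$
\|\cE(a,J_\eps W^\eps)\|\le Ce^{-c/\eps},\qquad
\Big\|W^\eps-\sum_{n<l}\eps^nW_n\Big\|\le C_l\eps^l\quad(l\ge0).
$$
If Assumption \ref{as2} also holds, one can take $T_1=T_*$.
\end{theorem}

\begin{theorem}\label{th2}
Under Assumption \ref{as3}, if $\|\Phi(0)\|_m\le\Lambda^{-60}$, then $\Phi$ has a zero $U$ with $\|U\|_{2m}\le\|\Phi(0)\|_m^{1/2}$.
\end{theorem}

\subsection{Proof of Theorem \ref{th1}}

By compactness, there are a complex neighborhood $\cU$ of $[0,T_*]\times\T^d$ and $R>0$ with the following properties. Near $\overline\cU$, the functions $W^0$ and $\cE_Y^{-1}$ and the coefficients of $L$ are holomorphic and bounded. So are, under Assumption \ref{as2}, the square roots of the symmetrizers and their inverses. Moreover $\cE$ and $\cF_j$ are uniformly bounded on the balls of radius $R$ centered at $(0,J_0W^0(Z))$.

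Let $\kappa\in(0,1]$. Let $\rho\le1$ be a function on an interval around $0$, positive inside, vanishing at both ends, and with $|\rho'|\le1/\kappa$. We set
$$
\delta(T,\xi)=\rho(\re T)-|\xi|-|\im T|/\kappa,\qquad
\cO=\{(T,X):\ \delta(T,\im X)>0\}.
$$
For a holomorphic function $f$ on $\cO$ with values in a Banach space, let
$$
\|f\|_{T,\xi}=\|f(T,\cdot+i\xi)\|_{H^2(\T^d)},\qquad
|f|_n=\sup_{\delta(T,\xi)>0}\delta(T,\xi)^n\|f\|_{T,\xi}.
$$
Cauchy's formula on a disc over which $\delta$ varies by at most $\delta/(n+1)$ gives Nagumo's inequalities
\begin{equation}\label{nag}
|\partial_{X_j}f|_{n+1}\le e(n+1)|f|_n,\qquad
|\partial_Tf|_{n+1}\le2e\kappa^{-1}(n+1)|f|_n .
\end{equation}
The following lemma, proved in Section \ref{seclin}, shows that solving $L\dot P=g$ regains exactly what a derivative loses.

\begin{lemma}\label{lemlin}
One can choose $\rho$, $\kappa$, $T_1$ and $M$ so that $[0,T_1]\times\T^d\subset\cO\subset\cU$ and, for all $n\ge1$ and all $g$ with $|g|_{n+1}<\infty$, the problem $L\dot P=g$, $\dot P_{|T=0}=0$ has a holomorphic solution on $\cO$ with
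$$
|\dot P|_n\le\frac Mn|g|_{n+1}.
$$
Under Assumption \ref{as2}, one can take $T_1=T_*$.
\end{lemma}

We fix these choices. For a small $r>0$, consider the Banach space of formal series $f=\sum_{n,j\ge0}\eps^na^jf_{n,j}$ with finite norm
$$
\tn f=\sum_{n,j}r^{n+j}\frac{j!}{(n+j)!}\,|f_{n,j}|_{n+j}.
$$
It has three properties, with constants independent of $r$.

(a) Products are continuous. Indeed $H^2(\T^d)$ is an algebra, and $(n+j)!/j!=(j+1)\cdots(j+n)$ is at least the product of the same expressions for $(n_1,j_1)$ and $(n_2,j_2)$ when $n=n_1+n_2$ and $j=j_1+j_2$.

(b) One has $\tn a\le Cr$ and, by (\ref{nag}), $\tn{\eps\partial_Zf}\le Cr\tn f$.

(c) If $f_{0,0}=0$, the solution of $L\dot P=\partial_{X_j}f$, $\dot P_{|T=0}=0$ satisfies $\tn{\dot P}\le2eM\tn f$. This follows from (\ref{nag}) and Lemma \ref{lemlin}, applied to each coefficient.

We look for $W=W^0+\dot W$, where $\dot W=(\dot P,\dot Y)$ has no constant term and $\tn{\dot W}\le r^{2/3}$. By Cauchy's inequalities, the $l$-linear Taylor coefficients of $\cE$ and $\cF_j$ at $(0,J_0W^0(Z))$ are bounded by $C^{l+1}$, together with two derivatives in $X$. By (a) and (b), the Taylor series converge for $\tn\cdot$ when $r$ is small, and
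\begin{align*}
\cE(a,J_\eps W)&=\cE_P\dot P+\cE_Y\dot Y+\cR_0(\dot W),\\
\cF_j(a,J_\eps W)&=\cF_j(0,J_0W^0)+\cF_{j,P}\dot P+\cF_{j,Y}\dot Y+\cR_j(\dot W).
\end{align*}
The remainders have no constant term. Each of their terms is at least quadratic in $\dot W$, or contains a factor $a$ or $\eps\partial_Z$. Hence $\tn{\cR_j}\le Cr$, and their Lipschitz constants are at most $Cr^{2/3}$. The system (\ref{sys}) becomes
$$
L\dot P=-\sum_{j\ge1}\partial_{X_j}\big(\cR_j-\cF_{j,Y}\cE_Y^{-1}\cR_0\big),\quad \dot P_{|T=0}=0,\qquad
\dot Y=-\cE_Y^{-1}(\cE_P\dot P+\cR_0).
$$
By (c), this defines a contraction of the ball $\tn{\dot W}\le r^{2/3}$ for small $r$, and we obtain a formal solution. At each order $n+j$, these equations are a linear Cauchy-Kovalevskaya problem whose source depends on lower orders only. The solution is therefore unique, hence real.

Let $\cO'=\{\delta>\delta_0\}$, with $\delta_0>0$ so small that $\cO'$ contains $[0,T_1]\times\T^d$, and let $a_0=r\delta_0/2$. Since $(n+j)!/j!\le2^{n+j}n!$, the sums $W_n=\sum_ja^jW_{n,j}$ converge for $|a|\le a_0$, and $\|W_n\|\le Ca_0^{-n}n!$ on $\cO'$. This proves {\bf i}.

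Since $n!\le(N+2)^n$ for $n\le N+2$, we have in the same way, for any series $f$,
$$
\sum_{n\le N+2}\sum_j|\eps'|^n|a|^j\|f_{n,j}(Z)\|\le C\tn f
\quad\mbox{if } Z\in\cO',\ |a|\le a_0,\ |\eps'|\le\eps_N:=\frac{a_0}{N+2}.
$$
We apply this to $\dot W$ and to $(\eps\partial_Z)^\beta W$ for $1\le|\beta|\le2$, whose norms are $O(r^{2/3})$. It follows that
$$
\eps'\mapsto\cE\Big(a,J_{\eps'}\sum_{n\le N}\eps'^nW_n\Big)
$$
is holomorphic in the disc $|\eps'|<\eps_N$, with a bound independent of $N$. It is $O(\eps'^{N+1})$ at the origin, so by the Schwarz lemma its norm at $\eps$ is at most $C(\eps/\eps_N)^{N+1}$. The choice $N=\lfloor a_0/(e\eps)\rfloor-2$ gives $\eps/\eps_N\le1/e$, and the first estimate of {\bf ii} follows. The second one follows from
$$
\sum_{l\le n\le N}(\eps/a_0)^nn!\le(\eps/a_0)^l\sum_{n\ge l}n^le^{-(n-l)}.\eqno\qed
$$

\subsection{Proof of Lemma \ref{lemlin}}\label{seclin}

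Suppose first that Assumption \ref{as2} holds. By (\ref{nag}), the terms coupling a block to the previous ones are bounded for $|\cdot|_{n+1}$ by $Cn$ times the $|\cdot|_n$ norms of the previous unknowns. It is thus enough to treat one block. After multiplying its unknown by the square root of the symmetrizer, the block reads
$$
\partial_Tp+\sum_jA_j\partial_{X_j}p+Bp=g,\qquad p_{|T=0}=0,
$$
where the $A_j$ are real and symmetric for real $Z$.

We replace this equation by its Galerkin projection on finitely many Fourier modes, which is an ODE with holomorphic coefficients. The projection is orthogonal in $H^2$ and commutes with complex translations of $X$, and $|p|_n<\infty$ by Gronwall's lemma. By Montel's theorem, it suffices to prove the estimate with $M$ independent of the number of modes.

Fix $(T,\xi)$ with $\delta(T,\xi)>0$, and join $0$ to $T$ by a real segment followed by a vertical one. For real $\tau$ one has $A_j(\tau,X+i\xi)=A_j(\tau,X)+O(|\xi|)$ in $C^2$. The $H^2$ energy estimate therefore gives
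\begin{equation}\label{real}
\Big|\frac d{d\tau}\|p\|_{\tau,\xi}\Big|\le C_0\big(\|p\|_{\tau,\xi}+|\xi|\,\|\nabla p\|_{\tau,\xi}\big)+\|g\|_{\tau,\xi},
\end{equation}
where $C_0$ depends only on the bounds available on $\cU$. By (\ref{nag}), $\|\nabla p\|_{\tau,\xi}\le4en\delta^{-n-1}|p|_n$.

Given $K\ge1$ and a small $\tau_1\le1/K$, we take $\rho(\tau)=\rho_0(e^{-K\tau}-e^{-K(T_*+\tau_1)})$ on $[0,T_*+\tau_1]$, and $\rho$ affine on $[-\tau_1,0]$ with $\rho(-\tau_1)=0$. For small $\rho_0$ one has $|\rho'|\le1$ and $\cO\subset\cU$. Moreover $\inf|\rho'|>0$, and $|\rho'|\ge K\rho\ge K|\xi|$ along the real segment. The integral of $|\rho'|\delta^{-n-1}$ over this segment is at most $\delta(\re T,\xi)^{-n}/n$. Gronwall's lemma yields
$$
\delta(\re T,\xi)^n\|p\|_{\re T,\xi}\le e^{C_0(T_*+1)}\Big(\frac{4eC_0}K|p|_n+\frac{|g|_{n+1}}{n\inf|\rho'|}\Big).
$$
On the vertical segment, the equation gives $\|\partial_Tp\|\le(Cn|p|_n+|g|_{n+1})\delta^{-n-1}$, and $\delta$ decreases at the rate $1/\kappa$. This segment thus adds at most $\kappa(C|p|_n+|g|_{n+1}/n)$ to $\delta(T,\xi)^n\|p\|_{T,\xi}$. For $K$ large and $\kappa$ small, the terms containing $|p|_n$ are absorbed, and the estimate follows.

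Without Assumption \ref{as2}, we argue in the same way on the whole system, with $\rho(\tau)=\rho_0-|\tau|/\kappa$, using on both segments the estimate just given for the vertical one. Any $T_1<\kappa\rho_0$ is then admissible.\qed

\subsection{Proof of Theorem \ref{th2}}

This is the usual iteration (compare \cite{SR,AL1}), with the dependence on $\Lambda$ made explicit. Let $\mathcal S_\vartheta$ be the projection on the Fourier modes with $(1+|\xi|^2)^{m/2}\le\vartheta$. Assume $\Phi(0)\ne0$, and set $\vartheta_0=\|\Phi(0)\|_m^{-1/10}\ge\Lambda^6$ and $\vartheta_{n+1}=\vartheta_n^{3/2}$. Starting from $U_0=0$, let $\dot U_n$ solve $\Phi'(U_n)\dot U_n=-\Phi(U_n)$, and put $U_{n+1}=U_n+\mathcal S_{\vartheta_n}\dot U_n$. We claim that
$$
\|\Phi(U_n)\|_m\le\vartheta_n^{-10},\qquad 1+\|U_n\|_{25m}\le\vartheta_n^5 .
$$
This is true for $n=0$. If it holds up to rank $n$, Assumption \ref{as3} gives $\|\dot U_n\|_0\le\Lambda\vartheta_n^{-10}$ and $\|\dot U_n\|_{23m}\le2\Lambda^2\vartheta_n^5$. Hence
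$$
\|\mathcal S_{\vartheta_n}\dot U_n\|_{2m}\le\Lambda\vartheta_n^{-8},\qquad
\|(1-\mathcal S_{\vartheta_n})\dot U_n\|_{2m}\le2\Lambda^2\vartheta_n^{-16}.
$$
The first bound shows that $\|U_{n+1}\|_{2m}\le2\Lambda\vartheta_0^{-8}\le\vartheta_0^{-7}\le1/\Lambda$. By Taylor's formula, $\|\Phi(U_{n+1})\|_m\le3\Lambda^3\vartheta_n^{-16}\le\vartheta_{n+1}^{-10}$. Finally $1+\|U_{n+1}\|_{25m}\le3\Lambda^2\vartheta_n^7\le\vartheta_{n+1}^5$. This proves the claim, and $U_n$ converges in $\mathbb E^{2m}$ to a zero of $\Phi$ of norm at most $\vartheta_0^{-7}$.\qed

\section{Application to the water-waves equations}\label{secWW}

\subsection{The equations}

The fluid occupies $\{b(\eps x)<z<\zeta(t,x)\}$, its depth is $h=\zeta-b$, and gravity equals $1$. The velocity potential $\phi$ is harmonic, has vanishing normal derivative at the bottom, and has trace $\psi$ at the surface. With $G\psi=(\partial_z\phi-\nabla\zeta\cdot\nabla\phi)_{|z=\zeta}$, the equations are
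\begin{equation}\label{WW}
\partial_t\zeta-G\psi=0,\qquad
\partial_t\psi+\zeta+\frac12|\nabla\psi|^2-\frac{(G\psi+\nabla\zeta\cdot\nabla\psi)^2}{2(1+|\nabla\zeta|^2)}=0 .
\end{equation}
The functions $\zeta$, $\nabla\psi$, $\partial_t\psi$ and $\nabla_{x,z}\phi$ are defined for $x\in\T^d_\eps$; the potential itself may grow linearly.

We flatten the domain by $z=b+yh$, $0\le y\le1$, and underline the traces at $y=1$. Following \cite{W3}, we look for
\begin{equation}\label{two}
h=H(S/\eps,Z),\qquad \phi=\Psi(Z)/\eps+F(S/\eps,y,Z),
\end{equation}
where $H$ and $F$ are $2\pi$-periodic in their first argument $\theta$. Set $(k,\omega)=(\nabla_XS,-\partial_TS)$ and $(V,\gamma)=(\nabla_X\Psi,-\partial_T\Psi)$. On profiles, $\nabla_x$ and $\partial_t$ act as
$$
D=k\partial_\theta+\eps\nabla_X,\qquad D_t=-\omega\partial_\theta+\eps\partial_T .
$$
With $\sigma=b+yH$, the vertical and horizontal velocities and the flux through $\{y=\mbox{const}\}$ are
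$$
w=F_y/H,\qquad u=V+DF-wD\sigma,\qquad q=w-u\cdot D\sigma .
$$
The Laplace equation and the bottom, kinematic and Bernoulli conditions are the vanishing of
\begin{align*}
E_1&=D\cdot(Hu)+q_y,\qquad E_2=q_{|y=0},\qquad E_3=D_tH-\underline q,\\
E_4&=D_t\uF-\gamma-\uw D_tH+\tfrac12(|\uu|^2+\uw^2)+b+H .
\end{align*}
Writing $F^\sharp=F_\theta-ywH_\theta$, we define
\begin{equation}\label{means}
\bar h=\av H,\quad Q=\Av{\int_0^1Hu\,dy},\quad
\cA=\av{H\uF_\theta},\quad \cB=\Av{\int_0^1HuF^\sharp dy}.
\end{equation}
The conservation of mass and of wave action take the following exact form.

\begin{lemma}\label{lemid}
For arbitrary $H>0$ and $F$, and arbitrary functions $b,V,k,\omega,\gamma$ of $Z$,
\begin{align*}
\eps(\partial_T\bar h+\nabla_X\cdot Q)&=\Av{\int_0^1E_1\,dy+E_2+E_3},\\
\eps(\partial_T\cA+\nabla_X\cdot\cB)&=\Av{\int_0^1F^\sharp E_1\,dy+F^\sharp_{|y=0}E_2+\underline{F}^\sharp E_3-H_\theta E_4}.
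\end{align*}
\end{lemma}
\begin{proof}
The first identity follows from $\av{Df}=\eps\nabla_X\av f$ and $\av{D_tf}=\eps\partial_T\av f$. For the second, consider the derivatives at fixed $z$,
$$
\mathcal D=D-H^{-1}(D\sigma)\partial_y,\qquad \partial_z=H^{-1}\partial_y,\qquad
\mathcal D_\theta=\partial_\theta-H^{-1}\sigma_\theta\partial_y .
$$
The last one commutes with the other two. Since $u=V+\mathcal DF$, $w=\partial_zF$ and $F^\sharp=\mathcal D_\theta F$, we get, with $\mathsf k=\frac12(|u|^2+w^2)$,
$$
D\cdot(HuF^\sharp)+\partial_y(qF^\sharp)-F^\sharp E_1
=H\mathcal D_\theta\mathsf k=\partial_\theta(H\mathsf k)-\partial_y(\sigma_\theta\mathsf k).
$$
Integrate over $\theta$ and $y$, and express $\underline q$ and $\underline{\mathsf k}$ in terms of $E_3$ and $E_4$. The terms $\av{\uw H_\theta D_tH}$ cancel, and $\av{\uF_\theta D_tH-H_\theta D_t\uF}=\eps\partial_T\cA$. This gives the result.
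\end{proof}

For $\eps=0$, the equations $E_j=0$ describe the periodic traveling waves over a flat bottom.

\begin{definition}\label{defwave}
Let $b\in\R$, $V\in\R^d$ and $k\in\R^d\setminus\{0\}$. A \emph{wave} is a smooth solution $(H,F,\omega,\gamma)$ of $E_1=\dots=E_4=0$ with $\eps=0$ such that $H>0$ is even in $\theta$, $F$ is odd, $\av{H\cos\theta}\ne0$, and $\fc:=k\cdot\uu-\omega$ does not vanish. Its \emph{parameters} are $P=(b,\bar h,V,k,\cA)$.

The wave is \emph{nondegenerate} if every solution $(\dot H,\dot F,\dot\omega,\dot\gamma)$ of the linearized equations, with $b,V,k$ fixed and $\bar h,\cA$ stationary, is a combination of $(H_\theta,F_\theta,0,0)$ and $(0,1,0,0)$.
\end{definition}

The condition on $\fc$ excludes stagnation points on the surface. By Lemma \ref{lemiso} below, $P$ is a local analytic coordinate on the set of nondegenerate waves. Thus (\ref{Wh}), with $\partial_Tb=0$ and the definitions (\ref{means}), is a closed system.

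\begin{remark}
A wave is a critical point of $\mathcal H-\omega\cA-\gamma\bar h$, where $\mathcal H=\av{\int_0^1H\mathsf k\,dy+\frac12(b+H)^2}$ is the mean energy. At fixed $b$, one therefore has $d\mathcal H=\gamma\,d\bar h+Q\cdot dV+\omega\,d\cA+\cB\cdot dk$. Hence (\ref{Wh}) is the system that Whitham \cite{W2} derives from the averaged Lagrangian $\omega\cA+\gamma\bar h-\mathcal H$.
\end{remark}

\subsection{Justification of Whitham's equations}\label{secmain}

\begin{theorem}[Waves of arbitrary amplitude]\label{thA}
Consider a family of nondegenerate waves depending smoothly on $X\in\T^d$. Assume that its parameters $P_{in}(X)$ are analytic, and that $V_{in}=\nabla\Psi_{in}$ and $k_{in}=\nabla S_{in}$ are gradients on $\R^d$. For every large enough integer $m$, there exist $T_1,c,C,\eps_0>0$ such that the following holds.\\
{\bf i.} The system (\ref{Wh}) has a unique analytic solution on $[0,T_1]\times\T^d$ with these data. We denote by $(H,F,\omega,\gamma)$ the corresponding waves, and set $S=S_{in}-\int_0^T\omega$.\\
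{\bf ii.} Let $\eps<\eps_0$ be such that $e^{iS_{in}/\eps}$ is periodic. There is a pair $(\zeta_{app},\psi_{app})$ such that every initial datum within $e^{-c/\eps}$ of $(\zeta_{app},\psi_{app})_{|t=0}$ in $H^{24m}(\T^d_\eps)$ generates a unique solution of (\ref{WW}) on $[0,T_1/\eps]$, and
$$
\|(\zeta-\zeta_{app},\psi-\psi_{app})\|_{2m}\le e^{-c/(3\eps)} .
$$
{\bf iii.} This solution satisfies, for $0\le t\le T_1/\eps$,
$$
\big\|(\zeta,\nabla\psi)-(b+H,\,V+k\uF_\theta)(S/\eps,\eps t,\eps x)\big\|_{C^m(\T^d_\eps)}\le C\eps .
$$
\end{theorem}

To state the second result, let $\omega_0=(|k|\tanh(\bar h|k|))^{1/2}$ and $\Omega=k\cdot V+\omega_0$. When $\cA=a^2\alpha$ and $a\to0$, the system (\ref{Wh}) reduces to the Saint-Venant equations followed by linear geometric optics:
\begin{equation}\label{lim}
\begin{aligned}
\partial_T\bar h+\nabla\cdot(\bar hV)&=0,&\qquad\partial_TV+\nabla(\tfrac12|V|^2+b+\bar h)&=0,\\
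\partial_T\alpha+\nabla\cdot(\alpha\,\partial_k\Omega)&=0,&\qquad\partial_Tk+\nabla\Omega&=0 .
\end{aligned}
\end{equation}

\begin{theorem}[Up to shocks and caustics]\label{thB}
Let $b$ be analytic and $T_*>0$ be arbitrary. Let $(\bar h,V,k,\alpha)$ be an analytic solution of (\ref{lim}) on $[0,T_*]\times\T^d$ such that $\bar h$, $|k|$ and $\alpha$ are positive and $V$, $k$ are gradients. For every large enough $m$, there is $a_0>0$ such that for $0<a<a_0$, the conclusions of Theorem \ref{thA} hold with $T_1=T_*$ for the Stokes waves with parameters $P_{in}=(b,\bar h,V,k,a^2\alpha)_{|T=0}$. The constants $c$, $C$ and $\eps_0$ do not depend on $a$.
\end{theorem}

\begin{remark}\label{remgen}
Stokes waves of small nonzero amplitude are nondegenerate at every depth, by Lemma \ref{lemsmall} below. Nondegeneracy is the invertibility of a Fredholm operator of index zero that depends analytically on the wave. In any connected analytic family containing a small Stokes wave, it therefore fails at most on a proper analytic subset.
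\end{remark}

\begin{remark}
Neither the hyperbolicity of (\ref{Wh}) nor the stability of the waves is assumed. In view of the instabilities of \cite{BM,BMV,HY}, we do not expect Theorem \ref{thA} to hold for unprepared data or for modulations of finite smoothness, although we do not prove this. The periodicity condition holds, for instance, if $k_{in}$ has its mean in $\mathbb Z^d$ and $1/\eps$ is an integer.
\end{remark}

\subsection{Construction of the approximate solution}\label{secapp}

Fix the H\"older index $s_0=26m+\frac12$. We take $P=(b,\bar h,V,k,\cA)$ and
$$
Y=(H,F,\omega,\gamma,\lambda_1,\lambda_2)\in\fY=C^{s_0+2}(\T)\times C^{s_0+2}(\T\times[0,1])\times\C^4,
$$
where $\lambda_1$ and $\lambda_2$ are Lagrange multipliers. We define
$$
\cE=\big(E_1,\ E_2,\ E_3-\lambda_1,\ E_4-\lambda_2\sin\theta,\ \av H-\bar h,\ \av{H\uF_\theta}-\cA,\ \av\uF,\ \av{H\sin\theta}\big),
$$
with values in $C^{s_0}(\T\times[0,1])\times C^{s_0+1}(\T)^3\times\C^4$. The equations for $P$ are $\partial_Tb=0$ and (\ref{Wh}), with $Q$ and $\cB$ given by (\ref{means}). This is a system of the form (\ref{sys}). Its nonlinearities are holomorphic, because they are built from derivatives in $(\theta,y)$, traces, means, products and $1/H$.

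\begin{lemma}\label{lemiso}
At a nondegenerate wave, with $\lambda_1=\lambda_2=0$, the derivative $\cE_Y$ is an isomorphism.
\end{lemma}
\begin{proof}
We use the good unknown $F^\natural=\dot F-yw\dot H$, which is an admissible change of variables since $w$ is smooth. For fixed $\omega$ and $\gamma$, the linearizations of $E_1,\dots,E_4$ are
$$
H(\mathcal D\cdot\mathcal D+\partial_z^2)F^\natural,\qquad
\partial_zF^\natural_{|y=0},\qquad
\partial_\theta(\fc\dot H)-\partial_NF^\natural,\qquad
\fc\,\partial_\theta\underline F^\natural+\fa\dot H,
$$
where $\partial_N=(\partial_z-D\sigma\cdot\mathcal D)_{|y=1}$ and $\fa=1+\fc\,\partial_\theta\uw$. Dropping $\fa\dot H$, and replacing $\partial_\theta$ by $\partial_\theta+1$ in the last two expressions, are compact perturbations. The resulting operator is invertible. Indeed, the last component determines $\underline F^\natural$; the first two then determine $F^\natural$, by Schauder theory for the Laplacian with Dirichlet data on top and Neumann data at the bottom; and the third determines $\dot H$. Since there are four scalar unknowns and four scalar constraints, $\cE_Y$ is Fredholm of index zero.

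For an element of its kernel, linearizing the identities of Lemma \ref{lemid} at $\eps=0$ gives $\dot\lambda_1=0$ and then $\dot\lambda_2\av{H\cos\theta}=0$. By nondegeneracy, this element is a combination of $(H_\theta,F_\theta)$ and $(0,1)$. The last two constraints force it to vanish.
\end{proof}

By the implicit function theorem, $\cE=0$ with $\eps=0$ locally determines $Y$ as an analytic function of $P$. These solutions are waves: the multipliers vanish by Lemma \ref{lemid}, the symmetry follows from uniqueness, and smoothness from ellipticity. In the setting of Theorem \ref{thA}, the Cauchy-Kovalevskaya theorem now gives point {\bf i}. Assumption \ref{as1} then holds for a small $T_*$, with $\cC=0$ and no dependence on $a$.

For Theorem \ref{thB} we first rescale the system. We set
$$
\cA=a^2\alpha,\qquad H=\bar h+a\hat H,\qquad F=\bar F(y)+a\hat F,\qquad \lambda_2=a\hat\lambda_2,
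$$
where $\hat H$ and $\hat F$ have zero mean in $\theta$. We split each of the first four components of $\cE$ into its mean and its oscillating part, and divide the latter by $a$. The constraint on $\av H$ becomes void. We divide $\av{H\sin\theta}$ by $a$, and the constraint and the conservation law for $\cA$ by $a^2$. The new maps are holomorphic near $a=0$, because for $a=0$ all the profiles are independent of $\theta$; in particular $\cB=a\av{\int Hu(\hat F_\theta-yw\hat H_\theta)dy}$ is $O(a^2)$.

Finally, let $V^0$ and $c^0$ be the values of $V$ and $\partial_k\Omega$ on the given solution of (\ref{lim}). We add to the equations for $V_i$ and $k_i$ the terms
$$
\sum_jV_j^0(\partial_jV_i-\partial_iV_j)\qquad\mbox{and}\qquad\sum_jc_j^0(\partial_jk_i-\partial_ik_j),
$$
which define $\cC$. For $d=2$, the curls of $V$ and $k$ then solve $\partial_Tf+\nabla\cdot(V^0f)=0$ and $\partial_Tf+\nabla\cdot(c^0f)=0$ with zero data. The added terms therefore vanish on the formal solution.

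\begin{lemma}\label{lemsmall}
In the setting of Theorem \ref{thB}, the rescaled system satisfies Assumptions \ref{as1} and \ref{as2}.
\end{lemma}
\begin{proof}
Let $a=\eps=0$. The mean equations involve only $(\bar F,\gamma,\lambda_1)$. They are solved by $\bar F=0$, $\lambda_1=0$, $\gamma=\frac12|V|^2+b+\bar h$, and their derivative there is invertible.

For $\bar F=0$, the first two oscillating equations say that $\hat F$ is the harmonic extension of $\hat\psi:=\hat F_{|y=1}$ to a flat strip of depth $\bar h$. Let $G_0$ be the multiplication of the $n$-th Fourier mode by $\omega_0(nk)^2$, and $\omega'=\omega-k\cdot V$. The remaining equations are
$$
-\omega'\hat H_\theta=G_0\hat\psi,\qquad
\hat H-\omega'\hat\psi_\theta=\hat\lambda_2\sin\theta,\qquad
\av{\hat H\hat\psi_\theta}=\alpha,\qquad\av{\hat H\sin\theta}=0 .
$$
They are solved by $\omega'=\omega_0$, $\hat\lambda_2=0$, $\hat H=H_1\cos\theta$ and $\hat\psi=(H_1/\omega_0)\sin\theta$, with $H_1=(2\alpha\omega_0)^{1/2}$.

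The linearization has index zero as in Lemma \ref{lemiso}. An element of its kernel has no mode $|n|\ge2$, since $\omega_0(nk)<|n|\omega_0(k)$. We can thus write $\dot H=p_1\cos\theta$ and $\dot\psi=p_2\sin\theta+p_3\cos\theta$. The first equation gives $p_3=0$ and $p_1-\omega_0p_2=-\dot\omega H_1/\omega_0$. The second gives $\dot\lambda_2=0$ and $p_1-\omega_0p_2=\dot\omega H_1/\omega_0$. Hence $\dot\omega=0$ and $p_1=\omega_0p_2$, and the constraint on the action gives $p_1=p_2=0$. Thus $\cE_Y$ is invertible.

On this solution $Q=\bar hV$ and $\omega=\Omega$. Moreover $\hat F=\hat\psi\cosh(\bar h|k|y)/\cosh(\bar h|k|)$, so that
$$
a^{-2}\cB=V\av{\hat H\hat\psi_\theta}+\bar hk\Av{\int_0^1\hat F_\theta^2dy}=\alpha V+\alpha\,\partial_k\omega_0 .
$$
The limit system is therefore (\ref{lim}), and Assumption \ref{as1} holds.

The operator $L$ is triangular for the ordering $b$, $(\bar h,V)$, $k$, $\alpha$. Thanks to $\cC$, the second diagonal block has the principal part of the Saint-Venant system in advective form, which is symmetrized by $\mathrm{diag}(1,\bar hI_d)$. The principal parts of the other blocks are $\partial_T$ and $\partial_T+c^0\cdot\nabla$. This is Assumption \ref{as2}.
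\end{proof}

In both cases Theorem \ref{th1} provides a formal solution and its truncation $W^\eps$. The term $W_0(a,\cdot)$ is the solution of (\ref{Wh}) in point {\bf i}. We note two further properties.

First, \emph{the multipliers vanish to all orders}. Indeed, the identities of Lemma \ref{lemid} hold for formal series, and their left-hand sides vanish. They give $\lambda_1=0$ and then $\lambda_2\av{H\cos\theta}=0$, where $\av{H\cos\theta}$ (or $\av{\hat H\cos\theta}$ after rescaling) is an invertible series.

Second, \emph{$P$, $\omega$ and $\gamma$ are even in $\eps$}. Indeed, the transformation $(\theta,\eps,F)\mapsto(-\theta,-\eps,-F)$ preserves $u$, $F^\sharp$ and $E_4$, and changes the sign of $w$, $q$, $E_1$, $E_2$ and $E_3$. It preserves $W^0$, and therefore the formal solution, by uniqueness.

Set $S^\eps=S_{in}-\int_0^T\omega^\eps$ and $\Psi^\eps=\Psi_{in}-\int_0^T\gamma^\eps$. The equations for $k$ and $V$ are linear, so they hold exactly for the truncated series: $\nabla S^\eps=k^\eps$ and $\nabla\Psi^\eps=V^\eps$. We define $h_{app}$ and $\phi_{app}$ by (\ref{two}), with $(H^\eps,F^\eps,S^\eps,\Psi^\eps)$, and put $\zeta_{app}=b+h_{app}$ and $\psi_{app}=\underline\phi_{app}$. By Theorem \ref{th1} and Cauchy's estimates in $Z$:
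\begin{itemize}
\item the residuals $E_1,\dots,E_4$ are $O(e^{-c_1/\eps})$ in $C^{26m}$ with respect to $(t,x,y)$, for some $c_1>0$;
\item $h_{app}$ and the first derivatives of $\phi_{app}$ are bounded in $C^{26m}$;
\item $(\zeta_{app},\psi_{app})$ satisfies the estimate of point {\bf iii}, because $H^\eps-H$ and $F^\eps-F$ are $O(\eps)$ and, by parity, $S^\eps-S=O(\eps^2)$.
\end{itemize}

\subsection{Tame estimates}\label{sectame}

Let $t_1=T_1/\eps$, and write $(\zeta,\psi)=(\zeta_{app},\psi_{app})+U$ with $U=(\eta,\chi)$. We denote by $\Phi(U)$ the pair formed by the left-hand sides of (\ref{WW}) and by $U_{|t=0}-U_{in}$, where $\|U_{in}\|_{H^{24m}}\le e^{-c/\eps}$. From now on $\uw$ and $\uu$ are the exact surface velocities,
$$
\uw=\frac{G\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\qquad\uu=\nabla\psi-\uw\nabla\zeta .
$$
The letter $p$ denotes exponents that may depend on $m$ and increase from line to line. Powers of $\eps$ are harmless in the nonlinear estimates, but the growth rate in the linear estimate must be uniform.

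\begin{lemma}\label{lemtame}
There is $m_0$, independent of $m$, such that for $\|U\|_{m_0}\le\eps^p$ and $s+m_0\le25m$, the maps $\mathcal N:U\mapsto G\psi,\uu,\uw$ satisfy, for $l\le2$,
\begin{multline*}
\|\mathcal N^{(l)}(U)(U_1,\dots,U_l)\|_s\le\eps^{-p}\Big(\sum_i\|U_i\|_{s+m_0}\prod_{j\ne i}\|U_j\|_{m_0}\\
+(1+\|U\|_{s+m_0})\prod_j\|U_j\|_{m_0}\Big).
\end{multline*}
For $U=0$, they differ from the values of $\underline q,\uu,\uw$ computed with $\phi_{app}$ by $O(\eps^{-p}e^{-c_1/\eps})$ in $\mathbb E^{24m}$. In particular $\|\Phi(0)\|_m\le2e^{-c/\eps}$ if $c<c_1$ and $\eps$ is small.
\end{lemma}
\begin{proof}
On the strip $\T^d_\eps\times(0,1)$ one has $(hu,q)=\bM\nabla_{x,y}\phi$, where $\bM$ is a uniformly positive symmetric matrix depending smoothly on $(h,\nabla h,\nabla b,y)$. We write $\phi=\phi_{app}+\chi+f$, where $f$ vanishes at $y=1$ and solves
\begin{equation}\label{ell}
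\int\bM\nabla_{x,y}f\cdot\nabla_{x,y}f'=\int\mathbf g\cdot\nabla_{x,y}f'
\quad\mbox{for all $f'$ vanishing at }y=1,
\end{equation}
with $\mathbf g=-\bM\nabla_{x,y}(\phi_{app}+\chi)$. The Lax-Milgram lemma gives $\|\nabla_{x,y}f\|_{L^2}\lesssim\|\mathbf g\|_{L^2}$, uniformly in the period.

A derivative of $f$ with respect to $x$, $t$ or $U$ solves (\ref{ell}) again, with a right-hand side made of derivatives of $\mathbf g$ and of products of derivatives of $\bM$ with lower order derivatives of $\nabla_{x,y}f$. The $j$-th derivative in $x$ is thus bounded by $\sum_{i\le j}\|\bM\|_{C^i}\|\mathbf g\|_{H^{j-i}}$, by induction and the inequality $\|\bM\|_{C^i}\|\bM\|_{C^{i'}}\lesssim\|\bM\|_{C^{i+i'}}$; the norms involve only $x$-derivatives. One more interpolation makes this bound tame, and the same holds after at most four derivatives in $(t,U)$.

Since $G\psi=-\nabla\cdot\int_0^1hu\,dy$, no derivative in $y$ is needed, and the estimates follow from the usual tame product rules \cite{Hamilton}. All the inequalities used are uniform in the period, and passing from $C^s$ to $H^s$ bounds on the approximate solution costs a power of $\eps$.

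For $U=0$, the right-hand side of (\ref{ell}) equals $\int E_1f'+\int_{y=0}E_2f'$. By Poincar\'e's inequality in $y$, $f$ and its derivatives are exponentially small. Moreover $\underline q=-\nabla\cdot\int_0^1hu\,dy+\int_0^1E_1dy+E_2$ for $\phi_{app}$, which gives the second assertion. Finally, if $G\psi$ is replaced by $\underline q$, the left-hand sides of (\ref{WW}) are $E_3$ and $E_4+\uw E_3$.
\end{proof}

We now linearize. By the shape derivative formula $dG(\dot\eta)\psi=-G(\uw\dot\eta)-\nabla\cdot(\uu\dot\eta)$ of \cite{LannesJAMS}, the good unknown $\varphi=\dot\chi-\uw\dot\eta$ turns the linearized equations with sources $(g_1,g_2')$ into
\begin{equation}\label{linear}
\partial_t\dot\eta+\nabla\cdot(\uu\dot\eta)-G\varphi=g_1,\qquad
\partial_t\varphi+\uu\cdot\nabla\varphi+\fa\dot\eta=g_2,
\end{equation}
where $g_2=g_2'-\uw g_1$ and $\fa=1+\partial_t\uw+\uu\cdot\nabla\uw$. Let
$$
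\nu_j=\sup_{t,y}\|(\partial_t,\nabla)(\bM,\uu,\fa)\|_{C^j(\T^d_\eps)},\qquad
|\varphi|_*=\|(1-\Delta)^{-1/4}\nabla\varphi\|_{L^2},
$$
and $N_s=\sum_{|\beta|\le s}(\|\partial^\beta\dot\eta\|_{L^2}+|\partial^\beta\varphi|_*)$. The next lemma shows that the growth rate is controlled by the \emph{derivatives} of the coefficients. This is what gives access to the time $T_*$.

\begin{lemma}\label{lemen}
Assume that $h$ and $\fa$ are bounded from below by a positive constant, and that $\bM$, $\uu$, $\fa$ and $\nu_1$ are bounded. Let $\Gamma_s$ be the sum of the $H^{s+1}$ norm of the data and the $L^\infty_tH^{s+1}$ norm of $(g_1,g_2)$. Then (\ref{linear}) has a solution, and
$$
N_s(t)\le C(1+t)^2e^{C\nu_1t}(\Gamma_s+\nu_{s+1}\Gamma_0).
$$
\end{lemma}
\begin{proof}
Let $G^{(\beta)}=[\partial^{\beta_1},[\partial^{\beta_2},\dots,G]]$ denote the iterated commutators of $G$ with $|\beta|$ derivatives in $x$. The operator $G$ is symmetric, and we claim that
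\begin{gather}
(G\varphi,\varphi)\approx|\varphi|_*^2,\qquad
|((\partial_tG)\varphi,\varphi)|+|(\uu\cdot\nabla\varphi,G\varphi)|\lesssim\nu_1|\varphi|_*^2,\label{G1}\\
|(G^{(\beta)}\varphi,\varphi')|\lesssim\nu_{|\beta|-1}|\varphi|_*|\varphi'|_*\qquad(\beta\ne0).\label{G2}
\end{gather}
Indeed, $(G\varphi,\varphi)$ is the minimum of $\int\bM\nabla_{x,y}f\cdot\nabla_{x,y}f$ over the extensions $f$ of $\varphi$. It is therefore comparable to the same quantity for $\bM=I$, which is given by the multiplier $|\xi|\tanh|\xi|$. This proves the equivalence.

For the minimizer $f$, one has $(G\varphi,\varphi')=\int\bM\nabla_{x,y}f\cdot\nabla_{x,y}f'$ for any extension $f'$ of $\varphi'$. Take for $f'$ the harmonic extension in the flat strip, and differentiate with respect to time or to translations of $\bM$, as in Lemma \ref{lemtame}. Every term contains a derivative of $\bM$, and we obtain (\ref{G2}) and the bound on $\partial_tG$. Take instead $f'=\uu\cdot\nabla_xf$. After an integration by parts in $x$, the integrand is quadratic in $\nabla_{x,y}f$ with coefficients $O(\nu_1)$. This completes the proof of (\ref{G1}).

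Since $|\varphi'|_*\le\|\varphi'\|_{H^1}$ and $\partial_jG^{(\beta)}=G^{(\beta+e_j)}+G^{(\beta)}\partial_j$, we deduce from (\ref{G2}) that
\begin{equation}\label{G3}
\|G^{(\beta)}\varphi\|_{L^2}\lesssim\nu_{|\beta|}(|\varphi|_*+|\nabla\varphi|_*).
\end{equation}
We also have $|\varphi|_*\le\|\varphi\|_{H^{1/2}}$ and $\|\nabla\varphi\|_{H^{1/2}}\lesssim|\varphi|_*+|\nabla\varphi|_*$.

Apply $\partial^\beta$, $|\beta|\le s$, to (\ref{linear}). By these inequalities, the commutators with $\uu$, $\fa$ and $G$ are bounded, in $L^2$ for the first equation and for $|\cdot|_*$ in the second, by
$$
\sum_{j=1}^s\nu_jN_{s+1-j}\lesssim\nu_1N_s+\nu_{s+1}N_0,
$$
where the last step is an interpolation. Take the scalar products of the two equations with $\fa\partial^\beta\dot\eta$ and $G\partial^\beta\varphi$. The terms $(\fa\partial^\beta\dot\eta,G\partial^\beta\varphi)$ cancel. By (\ref{G1}), the energy
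$$
\mathsf E_s^2=\sum_{|\beta|\le s}(\fa\partial^\beta\dot\eta,\partial^\beta\dot\eta)+(G\partial^\beta\varphi,\partial^\beta\varphi)\approx N_s^2
$$
satisfies $\frac d{dt}\mathsf E_s\lesssim\nu_1\mathsf E_s+\nu_{s+1}\mathsf E_0+\Gamma_s$, the middle term being absent for $s=0$. Gronwall's lemma gives the estimate. For existence, add a small viscosity to both equations. By (\ref{G1}) and (\ref{G2}) the estimates are uniform in the viscosity, and one can pass to the limit.
\end{proof}

\subsection{Proof of Theorems \ref{thA} and \ref{thB}}\label{secend}

We first check the sign of $\fa$ by the classical argument (see \cite{LannesJAMS}). For a periodic wave, the pressure is superharmonic, vanishes at the surface, and has vertical derivative $-1$ at the flat bottom. Its minimum is thus attained at the surface, and Hopf's lemma shows that $\fa$, which is minus its vertical derivative there, is positive.

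By Lemma \ref{lemtame} and the properties of the approximate solution, the hypotheses of Lemma \ref{lemen} hold uniformly for $\|U\|_{2m}\le\eps^p$, provided that $m$ and $p$ are large. In the setting of Theorem \ref{thA} we have $\nu_1\le C$. In that of Theorem \ref{thB}, the profiles are independent of $\theta$ up to $O(a)$, so that $\nu_1\le C(a+\eps)$.

Lemma \ref{lemen} bounds $\dot\eta$ and $\nabla\varphi$. The $L^2$ norm of $\varphi$, and the first two time derivatives of $(\dot\eta,\varphi)$, are then read from (\ref{linear}); we recover $\dot\chi=\varphi+\uw\dot\eta$. These steps cost a power of $\eps$ and a number of derivatives independent of $m$. The numbers $\nu_{s+1}$ are bounded in terms of $U$ by Lemma \ref{lemtame}. For large $m$, Assumption \ref{as3} therefore holds with
$$
\Lambda=\eps^{-p}e^{CT_1/\eps}\quad\mbox{(Theorem \ref{thA})},\qquad
\Lambda=\eps^{-p}e^{CaT_*/\eps}\quad\mbox{(Theorem \ref{thB})}.
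$$
Here $C$ is independent of $a$ and does not increase when $T_1$ is reduced. We reduce $T_1$ in the first case, and $a_0$ in the second, so that $\Lambda^{60}\le e^{c/(2\eps)}$ for small $\eps$. Since $\|\Phi(0)\|_m\le2e^{-c/\eps}$, Theorem \ref{th2} gives a solution with $\|U\|_{2m}\le e^{-c/(3\eps)}$. Point {\bf iii} follows from the corresponding estimate on the approximate solution.

It remains to prove uniqueness, for which $\eps$ is fixed. The difference $\dot U$ of two solutions solves the equations linearized at the first one, with a quadratic source. The $H^1$ norm of this source is at most $C\|\dot U\|_{H^m}^2\le C\|\dot U\|_{L^2}\|\dot U\|_{H^{2m}}$. The differential inequality for $\mathsf E_0$, with $\|\varphi\|_{L^2}$ added to the energy, and Gronwall's lemma give $\dot U=0$.\qed

\section{Application to the Green-Naghdi equations}\label{secGN}

\subsection{The equations}

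Let $u$ now denote the vertically averaged velocity, and set
$$
\Pi=\tfrac13h^3\nabla\cdot u-\tfrac12h^2\nabla b\cdot u,\qquad
\Pi_b=-\tfrac12h^2\nabla\cdot u+h\nabla b\cdot u,\qquad
\varpi=h\nabla\cdot u-\nabla b\cdot u .
$$
The operator $\mathcal T$ of \cite{AL1} is $\mathcal Tu=-\nabla\Pi+\Pi_b\nabla b$. For flows without potential vorticity, that is when $u+h^{-1}\mathcal Tu$ is a gradient $\nabla\psi$, the Green-Naghdi equations read (see \cite{DI})
\begin{equation}\label{GN}
\begin{gathered}
hu+\mathcal Tu=h\nabla\psi,\qquad\partial_th+\nabla\cdot(hu)=0,\\
\partial_t\psi+\zeta+u\cdot\nabla\psi-\tfrac12|u|^2-\tfrac12\varpi^2=0 .
\end{gathered}
\end{equation}
We write $h=H(S/\eps,Z)$ and $\psi=\Psi/\eps+F(S/\eps,Z)$, and regard $u$ as a function of $(\theta,Z)$. Replacing $\nabla$ by $D$ in $\Pi$, $\Pi_b$ and $\varpi$, the two-scale equations are the vanishing of
\begin{align*}
E_1&=H(V+DF-u)+D\Pi-\Pi_bDb,\qquad E_3=D_tH+D\cdot(Hu),\\
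E_4&=D_tF-\gamma+u\cdot(V+DF)-\tfrac12|u|^2-\tfrac12\varpi^2+b+H .
\end{align*}
The averages are now
$$
\bar h=\av H,\qquad Q=\av{Hu},\qquad\cA=\av{HF_\theta},\qquad\cB=\av{HuF_\theta-\Pi u_\theta}.
$$
Waves and nondegenerate waves are defined as in Definition \ref{defwave}, with $u$ as an additional even unknown and $\fc=k\cdot u-\omega$. They are the cnoidal waves \cite{EGS}.

\subsection{Justification of Whitham's equations}

\begin{theorem}\label{thC}
Theorems \ref{thA} and \ref{thB} hold for (\ref{GN}), with $\uF=F$ and $\omega_0^2=\bar h|k|^2/(1+\bar h^2|k|^2/3)$.
\end{theorem}

The cnoidal waves traveling in a given direction form a connected analytic family. By Remark \ref{remgen}, the nondegeneracy condition thus holds for almost all of them.

\begin{proof}
We go through the four points where the proof depends on the model.

\emph{Conservation laws.} The first identity of Lemma \ref{lemid} becomes $\eps(\partial_T\bar h+\nabla_X\cdot Q)=\av{E_3}$. For the second, consider
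$$
\mathsf e=Hu\cdot(V+DF)-\tfrac12\big(H|u|^2+\Pi D\cdot u+\Pi_bDb\cdot u\big)+\tfrac12(b+H)^2 .
$$
Its derivatives with respect to $DF$, $D\cdot u$, $u$ and $H$ are $Hu$, $-\Pi$, $E_1-D\Pi$ and $E_4+\gamma-D_tF$. Expanding $\av{\partial_\theta\mathsf e}=0$ gives
$$
\eps(\partial_T\cA+\nabla_X\cdot\cB)=\av{F_\theta E_3-H_\theta E_4-u_\theta\cdot E_1}.
$$

\emph{Fredholm property.} Write $u=u_1k+u_2k^\perp$, where $u_2$ is absent for $d=1$. We take $u_1\in C^{s_0+2}$ and $H,F,u_2\in C^{s_0+1}$. Since $D\cdot u=|k|^2\partial_\theta u_1+\eps\nabla_X\cdot u$ and $k^\perp\cdot D=\eps k^\perp\cdot\nabla_X$, the component $k^\perp\cdot E_1$ belongs to $C^{s_0+1}$, while $k\cdot E_1$, $E_3$ and $E_4$ belong to $C^{s_0}$. Up to compact operators, the linearization of $(E_3,E_4,k\cdot E_1,k^\perp\cdot E_1)$ at a wave is triangular. Its diagonal entries are
$$
\fc\,\partial_\theta\dot H,\qquad\fc\,\partial_\theta\dot F,\qquad\tfrac13|k|^4H^3\partial_\theta^2\dot u_1,\qquad-|k|^2H\dot u_2,
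$$
so it has index zero. The multipliers, the constraints and the parity argument are unchanged.

\emph{Small amplitude.} We also split $u=\bar u+a\hat u$. At $a=\eps=0$, the mean equations give $\bar u=V$, and the oscillating part of $E_1$ determines $\hat u$ from $\hat F$. Eliminating $\hat u$, we find the system solved in Lemma \ref{lemsmall}, with the new $\omega_0$, which still satisfies $\omega_0(nk)<|n|\omega_0(k)$ for $|n|\ge2$. Its solution has $\hat u=k\hat F_\theta/(1+\bar h^2|k|^2/3)$, and substituting in $\cB$ gives $a^{-2}\cB=\alpha\,\partial_k\Omega$ again.

\emph{Tame estimates.} The flux $\mathsf q=hu$ is determined by $\mathfrak t(\mathsf q,\mathsf q')=\int\mathsf q'\cdot\nabla\psi$ for all $\mathsf q'$, where
$$
\mathfrak t(\mathsf q,\mathsf q')=\int\bM(\mathsf q,\nabla\cdot\mathsf q)\cdot(\mathsf q',\nabla\cdot\mathsf q')
$$
is the form of $h+\mathcal T$, written in terms of fluxes. The matrix $\bM$ is uniformly positive and depends smoothly on $(h,\nabla h,\nabla b)$. The proof of Lemma \ref{lemtame} thus applies to $\mathsf q$ and $\nabla\cdot\mathsf q$, with $H(\mathrm{div})$ as the energy space.

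Let $\mathsf q_\varphi$ be the flux associated with a periodic potential $\varphi$, and set $G\varphi=-\nabla\cdot\mathsf q_\varphi$ and $|\varphi|_*=\|(1-\Delta)^{-1/2}\nabla\varphi\|_{L^2}$. The equivalence in (\ref{G1}) follows by comparison with $\bM=I$, and (\ref{G2}) and the bound on $\partial_tG$ follow by differentiation, as before. Next, with $\mathsf q=\mathsf q_\varphi$, the field $\mathsf q'=u\cdot\nabla\mathsf q+\mathsf q\,\nabla\cdot u-\mathsf q\cdot\nabla u$ has divergence $\nabla\cdot(u\,\nabla\cdot\mathsf q)$. Hence $(u\cdot\nabla\varphi,G\varphi)=-\mathfrak t(\mathsf q,\mathsf q')$, which is $O(\nu_1|\varphi|_*^2)$ after an integration by parts. So (\ref{G1})--(\ref{G3}) hold with $\uu=u$. In the commutator estimates, $H^{1/2}$ is replaced by $L^2$.

Put $\mathsf r=\nabla\psi-u$. The variation of $u$ is $\dot u=\mathsf q_{\dot\chi}/h+u'$, where, for all $u''$,
$$
\mathfrak t(hu',hu'')=\int\dot\eta\big(\mathsf r\cdot u''-\varpi(h\nabla\cdot u''-\nabla b\cdot u'')\big).
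$$
The linearization of (\ref{GN}) is then (\ref{linear}) with $\varphi=\dot\chi$ and $\fa=1$, and with the additional sources
$$
-\nabla\cdot(hu')\qquad\mbox{and}\qquad-\mathsf r\cdot\dot u+\varpi(\dot\eta\,\nabla\cdot u+h\nabla\cdot\dot u-\nabla b\cdot\dot u).
$$
We add $\|(\mathsf r,\varpi)\|_{C^j}$ to the definition of $\nu_j$. By the $H(\mathrm{div})$ estimates for $\mathsf q_{\dot\chi}$ and $hu'$, these sources are bounded in $H^s$ by $C(\nu_1N_s+\nu_{s+1}N_0)$. Lemma \ref{lemen} therefore still holds. In the setting of Theorem \ref{thB}, $\mathsf r$ and $\varpi$ are $O(a+\eps)$, so that $\nu_1\le C(a+\eps)$. We conclude as in Section \ref{secend}.
\end{proof}

\end{document}
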